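\documentclass[reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{defin}{Definition}[section]
\newtheorem{prop}[defin]{Proposition}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{cor}[defin]{Corollary}
\newtheorem{lm}[defin]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\ps}[2]{\langle#1,#2\rangle}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sI}{\mathcal{I}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\tS}{\mathsf{S}}
\newcommand{\tF}{\mathsf{F}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\Ind}{Ind}
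\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Dom}{Dom}

\title[Rieffel induction for closed quantum subgroups]{Rieffel induction for arbitrary closed quantum subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L67, 22D30, 46L08}
\keywords{Induction, locally compact quantum groups, closed quantum subgroups, Herz restriction theorem}

\begin{document}

\begin{abstract}
Let $\GG$ be any locally compact quantum group and $\BB$ a closed quantum subgroup, given only by a surjection $C_0^u(\GG)\to C_0^u(\BB)$. We define an explicit $L^1(\BB)$-valued inner product on a dense subspace of $L^2(\GG)$, prove that it is positive in the universal $C^*$-algebra of $\BB$, and show that the completed module implements the induction functor of Vaes. This was known for open subgroups, and for amenable subgroups of bornological quantum groups. The main step is a proof that the notions of closed quantum subgroup due to Woronowicz and to Vaes always coincide. Daws, Kasprzak, Skalski and So\l tan had conjectured that they differ.
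\end{abstract}

\maketitle

\section{Introduction}

For a closed subgroup $B$ of a locally compact group $G$, Rieffel \cite{Rieffel} described Mackey's induction of unitary representations \cite{Mackey} as the tensor product with a Hilbert $C^*_u(B)$-module $\sE(G)$. This module is a completion of $C_c(G)$. The inner product of $f$ and $g$ is the restriction of $f^**g$ to $B$, corrected by modular functions.

Induction for locally compact quantum groups is due to Kustermans \cite{KusInd} and Vaes \cite{Vaes}. Their constructions go through von Neumann algebras and give no such formula. Rieffel's description was recovered for open quantum subgroups by Kalantar, Kasprzak, Skalski and So\l tan \cite{KKSS}. Rivet \cite{Rivet} recovered it for a closed subgroup $\BB$ of a bornological quantum group $\GG$, assuming that several scaling constants equal $1$ and that $C^*_u(\BB)=C^*_r(\BB)$. He needs this amenability for the positivity of the inner product, and leaves open whether it can be dropped.

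In this paper we remove all of these hypotheses. We take any locally compact quantum group $\GG$ and any surjective morphism $\pi:C_0^u(\GG)\to C_0^u(\BB)$. We show that Rieffel's formula defines a Hilbert $C^*_u(\BB)$-module $\sE(\GG)$, and that $\sE(\GG)\ot_{C^*_u(\BB)}\sV$ is Vaes' induced representation for every representation of $\BB$ on a Hilbert module $\sV$ (Theorem \ref{thm:main}). No regularity or separability is assumed.

The hardest point comes first. Surjectivity of $\pi$ is Woronowicz's definition of a closed quantum subgroup, whereas Vaes' induction requires a normal embedding $\sL(\BB)\to\sL(\GG)$ of group von Neumann algebras. For groups, the passage from the first condition to the second is Herz's restriction theorem. Daws, Kasprzak, Skalski and So\l tan \cite{DKSS} showed that the second condition implies the first. They proved the converse for groups, for group duals, for compact $\BB$ and for discrete $\GG$, and conjectured that it fails in general. Kasprzak, Khosravi and So\l tan \cite{KKS} showed that the missing property is the integrability of the action of $\BB$ on $L^\infty(\GG)$, and Rivet and Yuncken \cite{RY} treated bornological subgroups. We prove that the two definitions are always equivalent (Theorem \ref{thm:closed}).

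The proof has two steps. A spectral radius estimate, in the spirit of \cite{CHH}, shows that the regular representation of $\GG$ is tempered on $\BB$. We then show that it cannot be disjoint from the regular representation of $\BB$, by taking square roots of smoothed states. This second step uses the monotonicity of interpolated forms of Pusz--Woronowicz and Uhlmann \cite{PW,Uhlmann}. Its abelian model is the fact that a singular measure is quasi-invariant under very few translations, see \cite{HMP}.

Section \ref{sec:module} provides a substitute for compactly supported functions, and Section \ref{sec:link} proves positivity together with the comparison with Vaes' functor. The operators $\rho_f$ used there, and the idea of comparing the two constructions through a multiplicative unitary, come from \cite{Rivet}. We finish by returning to the bornological case.

\section{Locally compact quantum groups}

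We collect standard facts from \cite{KV1,KV2,KusUniv,MRW}. Inner products are linear in the second variable, $\omega_{\xi,\eta}=\ps{\xi}{\cdot\,\eta}$, $\omega_\xi=\omega_{\xi,\xi}$, and $\Sigma$ is the flip.

\medskip
\paragraph{\textbf{Modular data.}}
The algebras $M=L^\infty(\GG)$ and $\hat M=\sL(\GG)$ act standardly on $H=L^2(\GG)$, and $M'\cap\hat M=\CC$. The multiplicative unitary $W\in M\ot\hat M$ gives $\Delta(m)=W^*(1\ot m)W$ and $\hat\Delta(y)=\Sigma W(y\ot1)W^*\Sigma$. The left Haar weight $\varphi$ has GNS map $\Lambda:\sN_\varphi\to H$ and Tomita operator $\tS=J\nabla^{1/2}$, and we put $\tF=\tS^*$. Dual objects carry a hat. The unitary antipode and the scaling group are $R(m)=\hat Jm^*\hat J$ and $\tau_t=\Ad\hat\nabla^{it}$, and dually. The unitaries $J\hat J$ and $\hat JJ$ are proportional.

The right Haar weight $\psi=\varphi R$ has GNS map $\Gamma(m)=\hat J\Lambda(R(m)^*)$. If $\delta$ is the modular element, the $m$ for which $m\delta^{1/2}$ extends to an element of $\sN_\varphi$ form a core for $\Gamma$, on which $\Gamma(m)=\Lambda(m\delta^{1/2})$. The modular group $\sigma'$ of $\psi$ commutes with $\tau$, and $\Delta\sigma'_t=(\sigma'_t\ot\tau_{-t})\Delta$.

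A group-like unitary $u\in\hat M$ normalizes $M$. It satisfies $\hat\tau_t(u)=u$ and $\hat R(u)=u^*$, so it commutes with $\nabla^{it}$ and $J$.

\medskip
\paragraph{\textbf{The convolution algebra.}}
For $\mu\in L^1(\GG)=M_*$ we write $\lambda(\mu)=(\mu\ot\id)(W)$, and $\lambda^u(\mu)$ for the corresponding element of $C^*_u(\GG)$. The dense $*$-algebra $L^1_\sharp(\GG)$ consists of the $\mu$ such that $\lambda(\mu)^*=\lambda(\mu^\sharp)$ for some $\mu^\sharp\in L^1(\GG)$. In that case also $\lambda^u(\mu)^*=\lambda^u(\mu^\sharp)$.

We say that $\mu$ has \emph{density} $\eta\in H$ if $\mu(m^*)=\ps{\Lambda(m)}{\eta}$ for all $m\in\sN_\varphi$. Then $\mu(\cdot\,m)$ has density $m\eta$ for each $m\in M$. By the construction of $\hat\varphi$ and biduality, $\mu$ has density $\eta$ if and only if $\lambda(\mu)\in\sN_{\hat\varphi}$ and $\hat\Lambda(\lambda(\mu))=\eta$, and these $\lambda(\mu)$ form a core for $\hat\Lambda$. The elements of $L^1_\sharp(\GG)$ with a density are dense in $L^1(\GG)$. Composing with $R$, so are those for which $|\mu(m)|\le C\|\Gamma(m)\|$ on $\sN_\psi$ for some $C$. Finally,
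\begin{equation}\label{eq:right}
\Gamma((\id\ot\mu)\Delta(m))=\hat JJ\lambda(\mu)J\hat J\,\Gamma(m),\qquad m\in\sN_\psi .
\end{equation}

\medskip
\paragraph{\textbf{Morphisms.}}
Let $\BB$ be a second locally compact quantum group. We put $N=L^\infty(\BB)$ and $\hat N=\sL(\BB)$, and its other data carry the subscript $\BB$. A morphism is a nondegenerate $*$-homomorphism $\pi:C_0^u(\GG)\to M(C_0^u(\BB))$ compatible with the coproducts. We write $\hat\pi:C^*_u(\BB)\to\hat M$ for the dual morphism followed by the regular representation. The associated bicharacter is the unitary $V\in N\ot\hat M$ with $(\mu\ot\id)(V)=\hat\pi(\lambda^u_\BB(\mu))$. It satisfies
\[
(\Delta_\BB\ot\id)(V)=V_{13}V_{23},\qquad(\id\ot\hat\Delta)(V)=V_{13}V_{12},
\]
and it is fixed by $R_\BB\ot\hat R$ and by $\tau_{\BB,t}\ot\hat\tau_t$. For $\omega\in\hat M_*$ we set
\[
a_\omega=(\id\ot\omega)(W),\qquad b_\omega=(\id\ot\omega)(V),
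\]
and we write $a_{\zeta,\zeta'}$, $b_{\zeta,\zeta'}$ when $\omega=\omega_{\zeta,\zeta'}$. The $a_\omega$ form the Fourier algebra of $\GG$. They lift to a dense subspace of $C_0^u(\GG)$, and $b_\omega$ is the image in $N$, under $\pi$, of the lift of $a_\omega$. The polar decomposition of the antipode gives
\begin{equation}\label{eq:star}
a_{\zeta,\zeta'}^*=a_{\tS\zeta,\tF\zeta'},\quad b_{\zeta,\zeta'}^*=b_{\tS\zeta,\tF\zeta'},\qquad\zeta\in\Dom\tS,\ \zeta'\in\Dom\tF .
\end{equation}

Put $Z=\Sigma V\Sigma$. Then $\beta(y)=Z(1\ot y)Z^*$ defines an action $\beta:\hat N\to\hat M\ot\hat N$ of $\hat\GG$. The maps $\Theta_\omega=(\omega\ot\id)\hat\Delta$ and $\beta_\omega=(\omega\ot\id)\beta$ satisfy
\begin{equation}\label{eq:mult}
\Theta_\omega((\mu\ot\id)(V))=(\mu(\cdot\,b_\omega)\ot\id)(V),\qquad\beta_\omega(\lambda_\BB(\mu))=\lambda_\BB(\mu(\cdot\,b_\omega)).
\end{equation}
In particular $\hat\Lambda_\BB(\beta_\omega(y))=b_\omega\hat\Lambda_\BB(y)$ for $y\in\sN_{\hat\varphi_\BB}$. Bounding a rank one projection by $1$, we get
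\begin{equation}\label{eq:key}
a_{\zeta,\zeta'}\,y\,a_{\zeta,\zeta'}^*\le\|\zeta'\|^2\Theta_{\omega_\zeta}(y),\qquad b_{\zeta,\zeta'}\,y\,b_{\zeta,\zeta'}^*\le\|\zeta'\|^2\beta_{\omega_\zeta}(y),
\end{equation}
for positive $y$ in $\hat M$ and in $\hat N$ respectively.

\section{Closed quantum subgroups}

\begin{defin}
The morphism $\pi$ is \emph{proper} if its range is contained in $C_0^u(\BB)$. We call $\BB$ a \emph{closed quantum subgroup} of $\GG$ if this range equals $C_0^u(\BB)$. We call it \emph{closed in the sense of Vaes} if $\hat\pi$ factors through a faithful normal unital $*$-homomorphism $\hat N\to\hat M$.
\end{defin}

If $\pi$ is proper, each $b_\omega$ belongs to the reduced algebra $C_0^r(\BB)$. If $\BB$ is a closed quantum subgroup, the $b_\omega$ are dense in it.

\begin{prop}\label{prop:normal}
If $\pi$ is proper, then $\hat\pi$ factors through a normal unital $*$-homomorphism $\hat N\to\hat M$.
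\end{prop}

The proof rests on four lemmas, in which $\pi$ is assumed to be proper.

\begin{lm}\label{lm:analytic}
Let $\xi\in H$ be nonzero. There are a self-adjoint $a\in M$ with $a\xi\neq0$ and a positive $\omega\in\hat M_*$ such that $b_\omega$ is entire for $\sigma'_\BB$ and $aya\le\Theta_\omega(y)$ for all $y\in\hat M^+$.
\end{lm}

\begin{proof}
Put $V_t=(\sigma'_{\BB,t}\tau_{\BB,t}\ot\id)(V)$. Then $(\Delta_\BB\ot\id)(V_t)=(V_t)_{13}V_{23}$, so $(\Delta_\BB\ot\id)(V_tV^*)=(V_tV^*)_{13}$. Hence $V_t=(1\ot u_t)V$ for a strongly continuous one-parameter group of unitaries $u_t\in\hat M$. Applying $\id\ot\hat\Delta$ shows that each $u_t$ is group-like.

Let $H_0$ be the dense space of vectors with compact spectrum for the representation $(s,t)\mapsto\nabla^{is}u_t$ of $\mathbb R^2$. It is stable under $\tS$ and $\tF$. Since
\[
(\sigma'_{\BB,t}\ot\id)(V)=(1\ot u_t\nabla^{it})V(1\ot\nabla^{-it}),
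\]
the element $b_{\zeta,\zeta}$ is entire for $\zeta\in H_0$.

Choose $\zeta,\zeta'\in H_0$ with $a_{\zeta,\zeta'}\xi\ne0$. After replacing $\zeta'$ by $i\zeta'$ if necessary, $a=a_{\zeta,\zeta'}+a_{\zeta,\zeta'}^*$ does not vanish on $\xi$. By \eqref{eq:star} and \eqref{eq:key} we can take $\omega=2\|\zeta'\|^2\omega_\zeta+2\|\tF\zeta'\|^2\omega_{\tS\zeta}$.
\end{proof}

\begin{lm}\label{lm:tempered}
The representation $\hat\pi$ factors through $C^*_r(\BB)$.
\end{lm}

\begin{proof}
Let $\mu\in L^1_\sharp(\BB)$ be nonzero, with $|\mu(m)|$ bounded by a multiple of $\|\Gamma_\BB(m)\|$. Put
\[
\nu=\mu*\mu^\sharp,\qquad s=\|\lambda_\BB(\nu)\|>0,\qquad y=(\nu\ot\id)(V)\ge0 .
\]
By the density of such $\mu$, it is enough to prove that $\|y\|\le s$. Suppose that $\|y\|>t>s$. Take a unit vector $\xi$ in the spectral subspace of $y$ for $[t,\infty)$, and take $a,\omega$ as in Lemma \ref{lm:analytic}. Put $b=b_\omega$ and $c=\|a\xi\|^2>0$. For $n$ even and $k\geq1$, Jensen's inequality and \eqref{eq:mult} give
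\begin{equation}\label{eq:lower}
t^kc^n\le t^k\ps{\xi}{a^n\xi}^2\le\|a^ny^ka^n\|\le\|\Theta_\omega^n(y^k)\|\le\|\nu^{*k}(\cdot\,b^n)\| .
\end{equation}

We now bound the last term. Writing $\nu^{*k}=\mu*(\mu^\sharp*\nu^{*(k-1)})$ and using \eqref{eq:right}, we find $C_0$ such that $|\nu^{*k}(m)|\le C_0s^k\|\Gamma_\BB(m)\|$ for all $k$ and all $m\in\sN_{\psi_\BB}$. Put $C=\max(1,\|\sigma'_{\BB,i/2}(b)\|)$, so that $\|\Gamma_\BB(mb)\|\le C\|\Gamma_\BB(m)\|$.

Let $0<\varepsilon<1$. Since $b\in C_0^r(\BB)$, we can write $b=f+r$ with $f\in\sN_{\psi_\BB}$ and $\|r\|\le\varepsilon$. Then
\[
b^n-r^n=\sum_{j=0}^{n-1}r^jfb^{n-1-j},\qquad\text{so}\qquad\|\Gamma_\BB(b^n-r^n)\|\le nC^n\|\Gamma_\BB(f)\| .
\]
Together with \eqref{eq:lower}, this gives
\[
t^kc^n\le C_0\|\Gamma_\BB(f)\|\,nC^ns^k+\varepsilon^n\|\nu\|^k .
\]
The constants $c$ and $C$ do not depend on $\varepsilon$. Choose first an integer $l\ge1$ with $Cs^l<ct^l$, and then $\varepsilon$ with $\varepsilon\|\nu\|^l<ct^l$. For $k=ln$ and $n$ large, the inequality fails.
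\end{proof}

We next use dual weights, for which we refer to \cite[Sections 2--4]{VaesImpl}. The crossed product $\hat\GG\ltimes\hat N$ is the $\sigma$-weakly closed span of $(M\ot1)\beta(\hat N)$. Its dual action is implemented by a unitary which acts trivially on the leg $H_\BB$. Integrating the dual action gives an operator valued weight $\mathsf E$ onto $\beta(\hat N)$. For a normal weight $\phi$ on $\hat N$, put $\tilde\phi=\phi\circ\beta^{-1}\circ\mathsf E$.

Suppose that $\phi$ is normal, semifinite and faithful (n.s.f.), with GNS map $\Lambda_\phi$ into the standard space $H_\BB$. Then $\tilde\phi$ is n.s.f., and $\beta$ intertwines the two modular groups. A GNS map for $\tilde\phi$ is given by $(m\ot1)\beta(y)\mapsto\Lambda(m)\ot\Lambda_\phi(y)$. By \cite[Lemma 3.11]{VaesImpl}, the Tomita operator $\tilde\tS$ is the closure of
\begin{equation}\label{eq:core}
\beta(x^*)(\eta\ot\Lambda_\phi(y))\longmapsto\beta(y^*)(\tS\eta\ot\Lambda_\phi(x)),\qquad x,y\in\sN_\phi,\ \eta\in\Dom\tS .
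\end{equation}
By \cite[Proposition 4.1]{VaesImpl}, the modular conjugation $\tilde J$ does not depend on $\phi$. The next lemma can also be deduced from Krajczok's theorem that standard implementations are compatible with morphisms \cite{Krajczok}.

\begin{lm}\label{lm:J}
We have $\tilde J=Z(J\ot\hat J_\BB)$. In particular $\tilde J\beta(y)\tilde J=1\ot\hat J_\BB y\hat J_\BB$.
\end{lm}

\begin{proof}
Take $\phi=\hat\varphi_\BB$ and let $\Xi$ be the vector on the left of \eqref{eq:core}. Let $\zeta\in\Dom\tF$ and $\zeta'\in\Dom\hat\tF_\BB$, and put $w=\beta_{\omega_{\eta,\tF\zeta}}(x)$. By \eqref{eq:star}, $b_{\eta,\tF\zeta}=(\omega_{\zeta,\tS\eta}\ot\id)(Z^*)$. Therefore
\begin{align*}
\ps{\Xi}{\tF\zeta\ot\hat\tF_\BB\zeta'}&=\ps{\hat\Lambda_\BB(w^*y)}{\hat\tF_\BB\zeta'}=\ps{\zeta'}{y^*b_{\eta,\tF\zeta}\hat\Lambda_\BB(x)}\\
&=\ps{\zeta\ot\zeta'}{(1\ot y^*)Z^*(\tS\eta\ot\hat\Lambda_\BB(x))}=\ps{\zeta\ot\zeta'}{Z^*\tilde\tS\,\Xi}.
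\end{align*}
Thus $Z^*\tilde\tS\subset\tS\ot\hat\tS_\BB$. Since $\nabla^{it}\ot\hat\nabla_\BB^{it}$ commutes with $Z$, it preserves the dense span of the vectors $\Xi$. This span is therefore a core for $\tS\ot\hat\tS_\BB$, and the inclusion is an equality. We conclude by uniqueness of the polar decomposition.
\end{proof}

For a normal state $\chi$ on $\hat N$, let $\xi_\chi$ be the vector representing it in the positive cone of $H_\BB$.

\begin{lm}\label{lm:uniform}
Let $\omega$ be a normal state on $\hat M$. There is $b\in C_0^r(\BB)$ such that $\ps{\xi_\chi}{b\xi_\chi}\ge1$ whenever $\chi=\nu\circ\beta_\omega$ for a normal state $\nu$ on $\hat N$.
\end{lm}

\begin{proof}
For a weight $\phi$ on a von Neumann algebra and an element $x$, set
\[
k_\phi(x)=\inf\{\phi(x_1^*x_1)+\phi(x_2x_2^*)\ :\ x=x_1+x_2\}.
\]
Suppose that $\phi$ is n.s.f.\ and $x\in\sN_\phi\cap\sN_\phi^*$. Then $k_\phi(x)$ is the infimum of $\|\Lambda_\phi(x)-\Xi\|^2+\|\nabla_\phi^{1/2}\Xi\|^2$ over a core for $\nabla_\phi^{1/2}$. Hence
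\begin{equation}\label{eq:k}
k_\phi(x)=\ps{\Lambda_\phi(x)}{\nabla_\phi(1+\nabla_\phi)^{-1}\Lambda_\phi(x)}\le\tfrac12\ps{\Lambda_\phi(x)}{J_\phi\Lambda_\phi(x^*)},
\end{equation}
and $k_\phi(x)>0$ if $x\ne0$.

Let $\chi$ be any normal state on $\hat N$, with support $p$. Choose an n.s.f.\ weight $\phi$ with $p$ in its centralizer and $\phi(p\cdot p)=\chi$. Then $\Lambda_\phi(p)=\xi_\chi$, the projection $e=\beta(p)$ is in the centralizer of $\tilde\phi$, and $\tilde\chi=\tilde\phi(e\cdot e)$. We have
\begin{equation}\label{eq:cut}
k_{\tilde\chi}(x)=k_{\tilde\phi}(exe),\qquad x\in\hat\GG\ltimes\hat N .
\end{equation}
Indeed, a decomposition of $x$ can be compressed by $e$. Conversely, a decomposition $exe=x_1+x_2$ gives $x=(x_1+x(1-e))+(x_2+(1-e)xe)$. Neither operation increases the quantity to be minimized.

Take $x=m\ot1$ with $m\in\sN_\varphi\cap\sN_\varphi^*$. The GNS vectors of $exe$ and $ex^*e$ are $e(\Lambda(m)\ot\xi_\chi)$ and $e(\Lambda(m^*)\ot\xi_\chi)$. The projection $\tilde Je\tilde J$ commutes with $e$ and fixes $H\ot\xi_\chi$, so both factors $e$ can be dropped from the right side of \eqref{eq:k}. By Lemma \ref{lm:J},
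\begin{equation}\label{eq:upper}
2k_{\tilde\chi}(m\ot1)\le\ps{\Lambda(m)\ot\xi_\chi}{Z(J\Lambda(m^*)\ot\xi_\chi)}=\ps{\xi_\chi}{b_{\Lambda(m),J\Lambda(m^*)}\xi_\chi}.
\end{equation}

All this applies also to the identity morphism of $\GG$, for which $\beta=\hat\Delta$, and to the state $\omega$. As $\sN_\varphi\cap\sN_\varphi^*$ is $\sigma$-weakly dense in $M$, \eqref{eq:cut} allows us to fix $m$ with $c=k_{\tilde\omega}(m\ot1)>0$.

Now let $\chi=\nu\circ\beta_\omega$. The normal unital completely positive map $\Phi=(\id\ot\nu)\beta:\hat N\to\hat M$ satisfies $\hat\Delta\Phi=(\id\ot\Phi)\beta$ and $\omega\Phi=\chi$. So $\id\ot\Phi$ maps $\hat\GG\ltimes\hat N$ to $\hat\GG\ltimes\hat M$, fixes $m\ot1$ and commutes with the dual actions. It follows that $\tilde\omega\circ(\id\ot\Phi)=\tilde\chi$. The Schwarz inequality for $\id\ot\Phi$ now gives $c\le k_{\tilde\chi}(m\ot1)$. By \eqref{eq:upper}, the element $b=(2c)^{-1}b_{\Lambda(m),J\Lambda(m^*)}$ has the required property.
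\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:normal}]
By Lemma \ref{lm:tempered} we can regard $\hat\pi$ as a representation of $C^*_r(\BB)$. By \eqref{eq:mult}, each $\beta_\omega$ preserves $C^*_r(\BB)$ and $\Theta_\omega\hat\pi=\hat\pi\beta_\omega$. Call a functional on $C^*_r(\BB)$ normal if it extends normally to $\hat N$.

We first show that $\hat\pi$ is not disjoint from the representation on $H_\BB$. Fix a normal state $\omega$ on $\hat M$, and take $b$ from Lemma \ref{lm:uniform}. The state $\omega\hat\pi$ is the weak$^*$ limit of a net of normal states $\nu_i$. Then the states $\chi_i=\nu_i\beta_\omega$ converge on $C^*_r(\BB)$ to the state $\chi=\omega\Theta_\omega\hat\pi$. Put $\xi_i=\xi_{\chi_i}$.

Choose $a=(\id\ot\omega_{\zeta,\zeta'})(W_\BB)$, with $\zeta,\zeta'\in H_\BB$ and $\|\zeta'\|=1$, such that $\|a^*-b\|\le1/2$. Then $|\ps{\xi_i}{a^*\xi_i}|\ge1/2$. After passing to a subnet, the functionals $y\mapsto\ps{\xi_i}{ya^*\xi_i}$ converge on $C^*_r(\BB)$ to a functional $\vartheta$. For a positive contraction $y\in C^*_r(\BB)$ we have $\limsup\|(1-y)\xi_i\|^2\le1-\chi(y)$, and this can be made arbitrarily small. Hence $\vartheta\ne0$.

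The Cauchy--Schwarz inequality and \eqref{eq:key}, applied to $\BB$, give
\[
|\vartheta(y)|^2\le\|a\|^2\chi(yy^*),\qquad|\vartheta(y)|^2\le(\omega_\zeta\ot\chi)\hat\Delta_\BB(y^*y).
\]
By the first inequality, $\vartheta$ is a coefficient of a multiple of $\hat\pi$. By the second it is normal, because $\hat N_*$ is an ideal in the convolution algebra $C^*_r(\BB)^*$. So the two representations are not disjoint.

Consequently the closed subspace $H_1=\{\xi\in H:\omega_\xi\hat\pi\text{ is normal}\}$ is nonzero. It is invariant under $\hat M'$. Let $\xi\in H_1$ and $\zeta,\zeta'\in H$. By \eqref{eq:key}, the functional $\omega_{a_{\zeta,\zeta'}^*\xi}\,\hat\pi$ is dominated by the normal functional $\|\zeta'\|^2\omega_\xi\hat\pi\beta_{\omega_\zeta}$, so it is normal. Thus $H_1$ is also invariant under $M$. Since $M'\cap\hat M=\CC$, we get $H_1=H$.
\end{proof}

\begin{thm}\label{thm:closed}
A morphism $\pi$ maps $C_0^u(\GG)$ onto $C_0^u(\BB)$ if and only if $\BB$ is closed in the sense of Vaes. In that case the restriction $a_\omega\mapsto b_\omega$ maps the Fourier algebra of $\GG$ onto that of $\BB$.
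\end{thm}

\begin{proof}
The ``if'' part is proved in \cite[Section 3]{DKSS}. Suppose that $\pi$ is onto. The kernel of the normal homomorphism $\hat\pi$ of Proposition \ref{prop:normal} is $q\hat N$ for a central projection $q$. Since $\Theta_\omega\hat\pi=\hat\pi\beta_\omega$, we have $(1-q)\beta_\omega(q)=0$ for all $\omega$. So $(1-q)b_\omega q=0$ by \eqref{eq:key}. The $b_\omega$ are dense in $C_0^r(\BB)$, hence $q\in N'\cap\hat N=\CC$ and $q=0$. The last statement says that $\omega\mapsto\omega\hat\pi$ maps $\hat M_*$ onto $\hat N_*$, which holds because $\hat\pi$ is faithful and normal.
\end{proof}

\section{The induction module $\sE(\GG)$}\label{sec:module}

From now on $\BB$ is a closed quantum subgroup of $\GG$, and $\hat\pi:\hat N\to\hat M$ is the embedding given by Theorem \ref{thm:closed}. It satisfies $\hat\pi(J_\BB yJ_\BB)=J\hat\pi(y)J$. As in \cite{Vaes}, put $\hat\pi'(y')=\hat J\hat\pi(\hat J_\BB y'\hat J_\BB)\hat J$ for $y'\in\hat N'$, and
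\[
\sI=\{u\in B(H_\BB,H)\ :\ uy'=\hat\pi'(y')u\ \text{ for all }y'\in\hat N'\}.
\]
Then $\sI^*\sI\subset\hat N$ and $J\sI J_\BB=\sI$. The representation of $\BB$ on $H$ by right translations is
\[
U=(\hat J_\BB\ot\hat J)V^*(\hat J_\BB\ot\hat J)=(1\ot\hat JJ)V(1\ot J\hat J)\in N\ot\hat M' .
\]
It satisfies $U^*=(\hat J_\BB\ot J)U(\hat J_\BB\ot J)$. It implements the right action of $\BB$ on $M$, which we write with flipped legs:
\begin{equation}\label{eq:alpha}
\alpha(m)=U(1\ot m)U^*\in N\ot M,\qquad(\alpha\ot\id)(W)=W_{23}V_{13}.
\end{equation}
For $h\in B(H)^+$ we consider the integral along $\BB$,
\[
T(h)=(\psi_\BB\ot\id)(U^*(1\ot h)U),
\]
which lies in the extended positive part of $B(H)$. If $h\in M'$, then $JT(h)J=(\varphi_\BB\ot\id)\alpha(JhJ)$. In particular, when $\GG=\BB$, such an $h$ has integral $T_\BB(h)=\varphi_\BB(J_\BB hJ_\BB)1$.

A vector $f\in H$ is \emph{bounded} if the formula
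\[
\rho_f\,\hat J_\BB\hat\Lambda_\BB(y)=\hat J\hat\pi(y)\hat Jf,\qquad y\in\sN_{\hat\varphi_\BB},
\]
defines a bounded operator. Then $\rho_f\in\sI$, and $f$ lies in the closure of its range. Bounded vectors are dense \cite{Connes}. We have $\rho_{uf}=u\rho_f$ for any intertwiner $u$ of $\hat N'$-modules, and $\rho_{\hat\Lambda_\BB(y)}=y$ when $\GG=\BB$. We write $\theta_f$ for the operator $g\mapsto\ps fgf$, and we fix an orthonormal basis $(e_j)$ of $H$.

\begin{lm}\label{lm:bounded}
The vector $f$ is bounded if and only if $T(\theta_f)$ is bounded. In that case $\rho_f\rho_f^*=T(\theta_f)$ and $\rho_f^*g=\Gamma_\BB((\id\ot\omega_{f,g})(U))$ for all $g\in H$.
\end{lm}

\begin{proof}
Put $c=(\id\ot\omega_{f,g})(U)$ and $\omega=\omega_{\hat Jf,\hat Jg}\circ\hat\pi$. Then $R_\BB(c)^*=(\id\ot\omega)(W_\BB^*)=\hat\lambda_\BB(\omega)$. So $c\in\sN_{\psi_\BB}$ with $\Gamma_\BB(c)=\eta$ if and only if $\omega\in L^1(\hat\BB)$ has density $\hat J_\BB\eta$. This means that
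\[
\ps{g}{\hat J\hat\pi(y)\hat Jf}=\ps{\eta}{\hat J_\BB\hat\Lambda_\BB(y)},\qquad y\in\sN_{\hat\varphi_\BB},
\]
that is, $\rho_f^*g=\eta$. It remains to note that $\omega_g(T(\theta_f))=\psi_\BB(c^*c)$.
\end{proof}

Let $\fn$ be the set of $x\in M'$ such that $T(xx^*)$ is bounded, and let
\[
\sD^1=\{x\xi\ :\ x\in\fn,\ \xi\in H\}.
\]
Equivalently, $f\in\sD^1$ if $\theta_f\le h$ for some $h\in M'$ with $T(h)$ bounded. So $\sD^1$ is a linear space of bounded vectors. For $f\in J\sD^1$ we put $\check\rho_f=J\rho_{Jf}J_\BB\in\sI$. Note that $y\check\rho_f=\check\rho_{yf}$ for $y\in\hat M$.

\begin{defin}
We denote by $\sD$ the space of $f\in\sD^1$ such that $\rho_f=\check\rho_{\check f}$ for some $\check f\in J\sD^1$, which is then unique. When $\GG=\BB$ we write $\sD^1(\BB)$ and $\sD(\BB)$.
\end{defin}

For $x\in\fn$ we have $\sum_j\rho_{xe_j}\rho_{xe_j}^*=T(xx^*)$. Hence, with $z=JxJ\in M$, there are bounded operators $K_x$ and $\check K_z=JK_x(J_\BB\ot J)$ from $H_\BB\ot H$ to $H$ such that
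\[
K_x(\eta\ot\xi)=\rho_{x\xi}\eta,\qquad\check K_z(\eta\ot\xi)=\check\rho_{z\xi}\eta .
\]
By Lemma \ref{lm:bounded}, $K_x^*g$ is obtained by applying $\Gamma_\BB$ to the entries of the column $(1\ot x^*)U(1\ot g)$. Since $1\ot x^*$ commutes with $\alpha(M)$, we get
\begin{equation}\label{eq:K}
mK_x=K_x\alpha(m),\qquad m\in M .
\end{equation}

\begin{prop}\label{prop:L1}
The following statements hold.
\begin{enumerate}
\item Every $\eta\in\sD^1(\BB)$ is the density of a functional $\mu_\eta\in L^1(\BB)$, and $\rho_\eta=\lambda_\BB(\mu_\eta)$.
\item Let $z\in J\fn J$, $\xi\in H$ and $g\in\sD^1$. Then $\eta=\check\rho_{z\xi}^*g$ belongs to $\sD^1(\BB)$. Moreover $\lambda_\BB(\mu_\eta)=\check\rho_{z\xi}^*\rho_g$ and $\|\mu_\eta\|\le C\|\xi\|$, where $C$ depends only on $z$ and $g$.
\item If $f\in\sD$, $\mu\in L^1_\sharp(\GG)$ and $\eta\in\sD(\BB)$, then $\lambda(\mu)f$ and $f\cdot\eta=\rho_f\eta$ belong to $\sD$.
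\end{enumerate}
\end{prop}

\begin{proof}
(1) Write $\eta=x\xi$ and put $k=J_\BB x^*J_\BB\in\sN_{\varphi_\BB}$. For $m\in\sN_{\varphi_\BB}$ we have $x^*\Lambda_\BB(m)=mJ_\BB\Lambda_\BB(k)$. So $\eta$ is the density of
\begin{equation}\label{eq:mu}
\mu_\eta=\omega_{J_\BB\Lambda_\BB(k),\xi}.
\end{equation}
Taking $x=h^{1/2}$, we also see that $\|\mu_\eta\|^2\le T_\BB(h)$ whenever $\theta_\eta\le h\in N'$.

(2) Let $\theta_g\le h\in M'$ with $T(h)$ bounded. Put
\[
h_1=(J_\BB\ot J)\alpha(JhJ)(J_\BB\ot J)\in N'\ot M'.
\]
By \eqref{eq:K}, $h^{1/2}\check K_z=\check K_zh_1^{1/2}$. Therefore
\[
\theta_\eta\le\check\rho_{z\xi}^*h\check\rho_{z\xi}\le\|\check K_z\|^2(\id\ot\omega_\xi)(h_1).
\]
The last operator lies in $N'$, and its integral is $\|\check K_z\|^2\omega_\xi(T(h))$. We conclude by (1).

(3) Let $\theta_f\le h\in M'$ with $T(h)$ bounded, and let $\mu=\omega_{\kappa,\kappa'}$ be any element of $L^1(\GG)$. Then $\theta_{\lambda(\mu)f}\le\|\kappa'\|^2h_2$, where
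\[
h_2=(\omega_\kappa\ot\id)(W(1\ot h)W^*)\in M'.
\]
As $T$ is an $\hat M$-bimodule map, $\|T(h_2)\|\le\|\kappa\|^2\|T(h)\|$. So $\lambda(\mu)\sD^1\subset\sD^1$. If $\mu\in L^1_\sharp(\GG)$, then $J\lambda(\mu)J=\lambda(\mu^\sharp R)$, so $\lambda(\mu)$ also preserves $J\sD^1$. Hence it preserves $\sD$ and commutes with $f\mapsto\check f$.

Next let $f=x\xi\in\sD^1$, and let $\theta_\eta\le k\in N'$ with $T_\BB(k)$ finite. Then $\theta_{\rho_f\eta}\le\|\xi\|^2K_x(k\ot1)K_x^*$. This operator belongs to $M'$ by \eqref{eq:K}. Its integral is $\|\xi\|^2T_\BB(k)K_xK_x^*$, because $K_x$ intertwines the actions of $\hat N'$. So $\rho_f\eta\in\sD^1$, and $\rho_{\rho_f\eta}=\rho_f\rho_\eta$. Applying this also to $J\check f$ and $J_\BB\check\eta$ finishes the proof.
\end{proof}

To produce elements of $\sD$ we use the positive operator $D=\hat J\hat\pi(\hat\delta_\BB)\hat J$. Since $\hat\pi(\hat\delta_\BB^{it})$ is group-like, $D^{it}$ normalizes $M$ and commutes with $J$.

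\begin{lm}\label{lm:dense}
The following statements hold.
\begin{enumerate}
\item If $f\in\sD^1\cap\Dom D^{1/2}$ and $D^{1/2}f\in J\sD^1$, then $f\in\sD$, and $\check f=D^{1/2}f$ up to a constant of modulus one.
\item There is a set $\mathfrak s\subset J\fn J$, with $\mathfrak sH$ total in $H$, such that for each $z\in\mathfrak s$ the space $\{\xi:z\xi=\check f\text{ for some }f\in\sD\}$ is dense in $H$.
\item The space $\sD$ is dense in $H$, and $\{\mu_\eta:\eta\in\sD(\BB)\}$ is dense in $L^1(\BB)$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) Let $y\in\hat N$ be such that $y\hat\delta_\BB^{1/2}$ extends to an element of $\sN_{\hat\varphi_\BB}$. The GNS vector of that element is $J_\BB\eta$, where $\eta=\hat\Lambda_\BB(J_\BB yJ_\BB)$. So
\[
\rho_f\hat J_\BB J_\BB\eta=\hat J\hat\pi(y)\hat JD^{1/2}f=\check\rho_{D^{1/2}f}J_\BB\hat J_\BB\eta .
\]
These $\eta$ are dense, and $\hat J_\BB J_\BB$ is proportional to $J_\BB\hat J_\BB$.

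(2) Let $a=a_{\zeta,\zeta'}$ with $\hat J\zeta'$ bounded. We have $(\varphi_\BB\ot\id)(V(1\ot\theta_{\zeta'})V^*)=\hat JT(\theta_{\hat J\zeta'})\hat J$, so \eqref{eq:alpha} gives
\begin{equation}\label{eq:coef}
(\varphi_\BB\ot\id)\alpha(aa^*)\le\|\zeta\|^2\|\rho_{\hat J\zeta'}\|^2 .
\end{equation}
Thus $a\in J\fn J$, and $\fn$ is $\sigma$-weakly dense in $M'$.

The unitaries $\hat\delta_\BB^{it}$ are eigenvectors of the modular group of $\hat\varphi_\BB$. So there is $r>0$ such that $\hat\Lambda_\BB(y)\mapsto\hat\Lambda_\BB(y\hat\delta_\BB^{-it})$ is $r^t$ times a unitary. Hence $\rho_{D^{it}f}\rho_{D^{it}f}^*=r^{2t}\rho_f\rho_f^*$ for bounded $f$. For $x\in\fn$ and $x_t=D^{it}xD^{-it}$, this gives $T(x_tx_t^*)=r^{2t}T(xx^*)$.

If $w$ is a complex translate of a Gaussian, then $x_w=\int w(t)x_t\,dt$ satisfies $x_wx_w^*\le\|w\|_1\int|w(t)|x_tx_t^*\,dt$, so $x_w\in\fn$. Let $\fn_0$ be the set of these $x_w$. Its elements are entire for $\Ad D^{it}$, with continuations in $\fn_0$. Each $x\in\fn$ is a strong$^*$ limit of elements $x_n\in\fn_0$ with $\sup_n\|T(x_nx_n^*)\|<\infty$.

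Put $\mathfrak s=J\fn_0J$. Consider the span of the vectors $zx\xi=xz\xi$ with $z\in\mathfrak s$, $x\in\fn_0$ and $\xi$ entire for $D^{it}$. It lies in $\sD^1\cap J\sD^1$ and is stable under $D^{\pm1/2}$. By (1) it lies in $\sD$, and $f\mapsto\check f$ maps it onto itself. This proves (2) and the density of $\sD$.

(3) When $\GG=\BB$, it follows that the closure of $\{\mu_\eta:\eta\in\sD(\BB)\}$ contains the functionals \eqref{eq:mu} for all $x\in\fn_0$ and all $\xi$. For $x_n\to x$ as above, $\Lambda_\BB(J_\BB x_n^*J_\BB)$ converges weakly to $\Lambda_\BB(J_\BB x^*J_\BB)$. So this closure contains $\omega_{J_\BB\Lambda_\BB(k),\xi}$ for all $k\in\sN_{\varphi_\BB}$, and equals $L^1(\BB)$.
\end{proof}

\begin{defin}\label{def:ip}
For $f,g\in\sD$, we define $\ps fg_\BB\in L^1(\BB)$ to be the functional with density
\[
\rho_f^*g=\Gamma_\BB\big((\id\ot\omega_{f,g})(U)\big).
\]
\end{defin}

This functional exists by Proposition \ref{prop:L1}, and $\lambda_\BB(\ps fg_\BB)=\rho_f^*\rho_g$.

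\begin{rmk}\label{rmk:formula}
In other words, $\ps fg_\BB$ is the coefficient $(\id\ot\omega_{f,g})(U)$ of the right regular representation, multiplied by $\delta_\BB^{1/2}$. For groups, $\sD$ contains $C_c(G)$ and this is Rieffel's inner product. For elements $f,g$ of a bornological quantum group, \eqref{eq:right} turns it into
\[
\varphi(\bar fg_{(1)})\,\pi(g_{(2)})\,\pi(\delta^{-1/2})\,\delta_\BB^{1/2}=\pi(f^**g)\,\pi(\delta^{-1/2})\,\delta_\BB^{1/2},
\]
which is the formula of \cite{Rivet}.
\end{rmk}

\begin{prop}\label{prop:ip}
The map $(f,g)\mapsto\lambda^u_\BB(\ps fg_\BB)$ is a positive definite $C^*_u(\BB)$-valued inner product on the right $\sD(\BB)$-module $\sD$.
\end{prop}

The identities $\ps fg_\BB^\sharp=\ps gf_\BB$ and $\ps{f}{g\cdot\eta}_\BB=\ps fg_\BB*\mu_\eta$ follow by applying the injective map $\lambda_\BB$, and $\ps ff_\BB=0$ forces $\rho_f=0$ and $f=0$. Positivity in $C^*_u(\BB)$ is the case $\sV=C^*_u(\BB)$ of Proposition \ref{prop:isometry} below, whose proof does not use it.

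\begin{defin}
The \emph{induction module} $\sE(\GG)$ is the completion of $\sD$ for this inner product. By Lemma \ref{lm:dense}(3) it is a Hilbert $C^*_u(\BB)$-module.
\end{defin}

\section{Link with Vaes' induction}\label{sec:link}

We recall the construction of \cite[Sections 3 and 4]{Vaes}, in the conventions of that paper. Let $X$ be a unitary corepresentation of $\BB$ on a Hilbert module $\sV$ over some $C^*$-algebra. We write $X(\mu)=(\mu\ot\id)(X)$. There is a strict $*$-homomorphism $\pi_l:\hat N\to\sL(H\ot\sV)$ with $(\id\ot\pi_l)(W_\BB)=V_{12}X_{13}$. Put
\[
\sF=\sI\ot_{\pi_l}(H\ot\sV).
\]
The algebra $\hat M$ acts on $\sF$ through $\sI$, and $\hat M'$ acts through the factor $H$.

The multiplicative unitary $\hat V=(J\ot J)W(J\ot J)\in M'\ot\hat M$ satisfies $\hat\Delta(y)=\hat V(y\ot1)\hat V^*$. Put $\tilde V=(\id\ot\hat\pi)(\hat V_\BB)=(J_\BB\ot J)V(J_\BB\ot J)$. Then $\sI$ carries the coaction $\alpha_\sI(u)=\hat V(u\ot1)\tilde V^*$. There is a strict representation of $M'$ on $\sF$ which carries $\hat V$ to the unitary $Y\in\sL(\sF\ot C^*_r(\GG))$ given by
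\[
Y(u\ot\eta\ot y)=\alpha_\sI(u)\ot\hat V_{13}(\eta\ot y),\qquad u\in\sI,\ \eta\in H\ot\sV,\ y\in C^*_r(\GG).
\]
The induced module $\Ind\sV$ is the space of bounded maps $H\to\sF$ which intertwine the actions of $M'$ and of $\hat M'$. Evaluation identifies $H\ot\Ind\sV$ with $\sF$. The induced corepresentation $X'$ is determined by the fact that the action of $\hat M$ on $\sF$ carries $W$ to $W_{12}X'_{13}$.

We now write down elements of $\Ind\sV$. Let $z\in J\fn J$. As $\check K_z$ is bounded, there is a bounded map
\[
P_z:H\ot H\ot\sV\to\sF,\qquad P_z(\xi\ot\zeta\ot v)=\check\rho_{z\xi}\ot\zeta\ot v .
\]
Expanding the second leg in the basis $(e_j)$ shows that $P_z(\Xi\ot v)$ depends only on $v$ and $(z\ot1)\Xi$, and does so linearly. Combining \eqref{eq:alpha} with \eqref{eq:K} and conjugating by $J$ and $J_\BB$, we get
\begin{equation}\label{eq:cov}
\hat V(\check K_z\ot1)\tilde V_{13}^*=(\check K_z\ot1)\hat V_{23}.
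\end{equation}
Hence $Y(P_z\ot1)=(P_z\ot1)\hat V_{14}\hat V_{24}$. By the pentagon equation, $\hat V_{14}\hat V_{24}\hat V_{12}^*=\hat V_{12}^*\hat V_{24}$. So $P_z\hat V_{12}^*$ intertwines the action of $M'$ on the second leg with its action on $\sF$. It clearly does the same for $\hat M'$. For $f=z\xi\in J\sD^1$ and $v\in\sV$, we can therefore define $[f,v]\in\Ind\sV$ by
\begin{equation}\label{eq:bracket}
\zeta\ot[f,v]=P_z(\hat V^*(\xi\ot\zeta)\ot v),\qquad\zeta\in H .
\end{equation}
Since $z\ot1$ commutes with $\hat V$, this element does not depend on the factorization of $f$, and it is linear in $f$. It is continuous in $\xi$ for fixed $z$. Inverting $\hat V^*$ in \eqref{eq:bracket} gives
\begin{equation}\label{eq:slice}
(\ps{\zeta}{\cdot}\ot\id)(\check\rho_f\ot\zeta'\ot v)=[df,v],\qquad d=(\id\ot\omega_{\zeta,\zeta'})(\hat V)\in M'.
\end{equation}

\begin{prop}\label{prop:isometry}
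For $f,g\in\sD$ and $v,w\in\sV$ we have
\[
\ps{[\check f,v]}{[\check g,w]}=\ps{v}{X(\ps fg_\BB)w}.
\]
\end{prop}

\begin{proof}
Write $\check f=z\xi$ and $\check g=z'\xi'$. Let $\zeta,\zeta'\in H$ with $\hat J\zeta'$ bounded, and let $d$ be as in \eqref{eq:slice}. There is a bounded operator $Q$ with $Q\hat\Lambda_\BB(y)=\hat\pi(y)\zeta'$. If $\mu\in L^1(\BB)$ has density $\eta$, then $(\mu(\cdot\,m)\ot\id)(V)\zeta'=Qm\eta$ for $m\in N$. Taking for $m$ the coefficients of $X$, we get
\[
\pi_l(\lambda_\BB(\mu))(\zeta'\ot w)=(Q\ot1)X(\eta\ot w).
\]
We apply this to the functionals of Proposition \ref{prop:L1}(2). For elementary tensors $\Xi\in H\ot H$, and then by continuity for all $\Xi$, we obtain
\[
\ps{P_z(\Xi\ot v)}{\rho_g\ot\zeta'\ot w}=\ps{v}{X(\mu_\Xi)w},
\]
where
\[
\mu_\Xi(m)=\ps{(Q^*\ot1)\Sigma\Xi}{(m\ot1)\check K_z^*g},\qquad m\in N.
\]
The functional $\mu_\Xi$ is normal and does not depend on $X$. With $\Xi=\hat V^*(\xi\ot\zeta)$, \eqref{eq:bracket} and \eqref{eq:slice} give
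\begin{equation}\label{eq:smooth}
\ps{[\check f,v]}{[d\check g,w]}=\ps{v}{X(\mu_\Xi)w}.
\end{equation}

We identify $\mu_\Xi$ by taking $X=W_\BB$. In this case $\pi_l(y)=\Sigma\tilde V(y\ot1)\tilde V^*\Sigma$, so $u\ot\zeta_1\ot v\mapsto\alpha_\sI(u)(v\ot\zeta_1)$ is an isometry from $\sF$ to $H\ot H$. By \eqref{eq:cov} it sends $\zeta_1\ot[f_1,v]$ to $\check\rho_{f_1}v\ot\zeta_1$. So \eqref{eq:smooth} shows that $\lambda_\BB(\mu_\Xi)=\rho_f^*\check\rho_{z'd\xi'}$.

We return to a general $X$. For $\xi_1\in H$, let $\nu_{\xi_1}\in L^1(\BB)$ be the functional with density $\check\rho_{z'\xi_1}^*f$. By Proposition \ref{prop:L1}(2), $\lambda_\BB(\mu_\Xi)^*=\lambda_\BB(\nu_{d\xi'})$. Thus $\mu_\Xi\in L^1_\sharp(\BB)$ and $X(\mu_\Xi)^*=X(\nu_{d\xi'})$. Taking adjoints in \eqref{eq:smooth}, we find that
\[
\ps{[z'\xi_1,w]}{[\check f,v]}=\ps{w}{X(\nu_{\xi_1})v}
\]
for $\xi_1=d\xi'$. Both sides are antilinear and continuous in $\xi_1$, again by Proposition \ref{prop:L1}(2). The operators $d$ span a dense subspace of $JC_0^r(\GG)J$, so the equality also holds for $\xi_1=\xi'$. As $\nu_{\xi'}=\ps gf_\BB$, this is the statement with $f$ and $g$ exchanged.
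\end{proof}

This completes the proof of Proposition \ref{prop:ip}.

\begin{lm}\label{lm:onto}
The elements $[\check f,v]$, with $f\in\sD$ and $v\in\sV$, are total in $\Ind\sV$.
\end{lm}

\begin{proof}
Let $\sE_0$ be their closed span. By Lemma \ref{lm:dense}(2) it contains $[z\xi,v]$ for all $z\in\mathfrak s$ and $\xi\in H$. By \eqref{eq:bracket}, $H\ot\sE_0$ then contains the range of $P_z$ for all $z\in\mathfrak s$.

The closed span of the operators $\check\rho_{f_1}y\check\rho_{f_2}^*$, with $f_1,f_2\in\mathfrak sH$ and $y\in\hat N$, is a $C^*$-algebra acting nondegenerately on $H$. Let $(c_i)$ be an approximate unit for it, and let $u\in\sI$ and $\eta\in H\ot\sV$. Then $c_iu\ot\eta\in H\ot\sE_0$. The bounded net $u^*(1-c_i)^2u$ tends strongly to $0$ and $\pi_l$ is strict, so $c_iu\ot\eta\to u\ot\eta$. Hence $H\ot\sE_0=\sF$.
\end{proof}

\begin{lm}\label{lm:left}
For $\nu\in L^1_\sharp(\GG)$, $f\in J\sD^1$ and $v\in\sV$ we have $X'(\nu)[f,v]=[\lambda(\nu)f,v]$.
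\end{lm}

\begin{proof}
Write $f=z\xi$ and $\overline{\nu^\sharp}=\omega_{\kappa,\kappa'}$. Then $\lambda(\nu)$ and $X'(\nu)$ are the slices of $W^*$ and $X'^*$ by $\omega_{\kappa,\kappa'}$. Put $y_j=(\omega_{\kappa,e_j}\ot\id)(W^*)$ and $\zeta_j=\lambda(\omega_{e_j,\kappa'})\zeta$. By the definition of $X'$,
\[
\zeta\ot X'(\nu)[f,v]=\sum_jy_j\cdot P_z(\hat V^*(\xi\ot\zeta_j)\ot v).
\]
Let $z_1\in M$ be the square root of $\sum_jy_jzz^*y_j^*=(\omega_\kappa\ot\id)\Delta(zz^*)$. It belongs to $J\fn J$, because $T$ is an $\hat M$-bimodule map. We can write $y_jz=z_1s_j$ with $\sum_js_js_j^*\le1$. The sum above is then $P_{z_1}(\Xi\ot v)$, where $\Xi=\sum_j(s_j\ot1)\hat V^*(\xi\ot\zeta_j)$. Moreover
\[
(z_1\ot1)\Xi=(\omega_{\kappa,\kappa'}\ot\id\ot\id)(W_{12}^*\hat V_{23}^*W_{13})(f\ot\zeta)=\hat V^*(\lambda(\nu)f\ot\zeta),
\]
since $\hat V_{23}W_{12}\hat V_{23}^*=W_{13}W_{12}$. Hence $P_{z_1}(\Xi\ot v)=\zeta\ot[\lambda(\nu)f,v]$.
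\end{proof}

\begin{thm}\label{thm:main}
Let $\GG$ and $\BB$ be locally compact quantum groups and let $\pi$ be a morphism from $C_0^u(\GG)$ onto $C_0^u(\BB)$. The inner product of Definition \ref{def:ip} is positive in $C^*_u(\BB)$, and left convolution on $\sD$ extends to a nondegenerate representation of $C^*_u(\GG)$ on $\sE(\GG)$. For every nondegenerate representation of $C^*_u(\BB)$ on a Hilbert module $\sV$, the map $f\ot v\mapsto[\check f,v]$ extends to a unitary equivalence of representations of $\GG$,
\[
\sE(\GG)\ot_{C^*_u(\BB)}\sV\cong\Ind\sV .
\]
\end{thm}

\begin{proof}
The right side is defined by Theorem \ref{thm:closed}, and the left side by Proposition \ref{prop:ip}. The map preserves inner products by Proposition \ref{prop:isometry}, and it has dense range by Lemma \ref{lm:onto}. By Lemma \ref{lm:left} it carries left convolution by $\nu\in L^1_\sharp(\GG)$ to $X'(\nu)$. The case $\sV=C^*_u(\BB)$ gives the representation of $C^*_u(\GG)$ on $\sE(\GG)$, and the general case gives the equivalence.
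\end{proof}

\begin{cor}
Let $\sA(\BB)$ be a closed quantum subgroup of a bornological quantum group $\sA(\GG)$ in the setting of \cite{Rivet}, with $\BB$ not necessarily amenable. Then the inner product of \cite{Rivet} is positive in $C^*_u(\BB)$, and the completion of $\sA(\GG)$ is the module $\sE(\GG)$ of Theorem \ref{thm:main}.
\end{cor}

\begin{proof}
Put $\sA=\sA(\GG)$. We use the following facts from \cite{RY,Rivet}. The operators $J$ and $\hat J$ restrict to bounded maps of $\Lambda(\sA)$. The operators $D^{\pm1/2}$ preserve $\Lambda(\sA)$, since the powers of $\hat\delta_\BB$ are multipliers of the convolution algebra. Finally, $\|\rho_{\Lambda(f)}\|$ is bounded on bounded subsets of $\sA$.

Every element of $\sA\hat\ot\sA$ is a series $\sum t_nf_n\ot g_n$, with $(t_n)$ summable and $(f_n)$, $(g_n)$ bounded. As the Galois maps are isomorphisms, each $a\in\sA$ is such a series of coefficients $a_{\Lambda(f_n),\Lambda(g_n)}$. So \eqref{eq:coef} gives $\sA\subset J\fn J$, with uniform bounds on bounded sets. As $\sA$ is essential, each of its elements is also such a series of products. Hence $\Lambda(\sA)\subset J\sD^1$, and applying $J$ gives $\Lambda(\sA)\subset\sD^1$.

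By Lemma \ref{lm:dense}(1), $\Lambda(\sA)\subset\sD$ and $f\mapsto\check f$ is a bijection of $\Lambda(\sA)$. The proof of Lemma \ref{lm:onto}, with $\mathfrak s=\sA$, shows that $\Lambda(\sA)C^*_u(\BB)$ is total in $\sE(\GG)$. Since $\Lambda(\sA)$ is stable under the right action of $\sA(\BB)$, it is dense. The two inner products agree by Remark \ref{rmk:formula}.
\end{proof}

\end{document}
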